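# Reductions of two-dimensional crystalline and semistable representations in arbitrary weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime. For every weight $k$ we give an explicit formula for the mod $p$ reduction of the crystalline representation $V_{k,a_p}$ of $G_{\mathbb Q_p}$. It holds for all slopes $v(a_p)$ outside an explicit finite subset of $\frac12\mathbb Z$. We deduce the Breuil–Buzzard–Emerton conjecture and the local form of Gouvêa's $\frac{k-1}{p+1}$ bound, with no genericity hypothesis. We prove the analogous formula for the semistable representations $V_{k,\mathcal L}$ when $k\ge p+2$ and $v(\mathcal L)<-\lfloor\log_p(k-2)\rfloor$. The proof expands periods as Hahn series and locates their dominant coefficients by a minimum principle.

## 1. Introduction

Throughout, $p$ is odd, $v(p)=1$, $k\ge2$ and $r=k-1$. The coefficient field $E/\mathbb Q_p$ is finite and sufficiently large, and we fix $\sqrt p\in E$. Put $u=[p^\flat]$ and $B_{\rm st}=B_{\rm cris}[\log u]$, with $\log p=0$ and monodromy $\mathsf N(\log u)=1$.

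We consider $V=\mathrm{Hom}_{E,\varphi,\mathsf N,\mathrm{Fil}}(D,B_{\rm st}\otimes E)$ for two families of modules $D$, with filtration jumps $0$ and $r$.

* $V_{k,a_p}$, for $v(a_p)>0$: here $\varphi e_1=p^re_2$, $\varphi e_2=-e_1+a_pe_2$, $\mathsf N=0$ and $\mathrm{Fil}^r=Ee_1$.
* $V_{k,\mathcal L}$: here $\varphi e_1=p^{k/2}e_1$, $\varphi e_2=p^{k/2-1}e_2$, $\mathsf Ne_1=e_2$ and $\mathrm{Fil}^r=E(e_1+\mathcal Le_2)$.

Up to twist, these include all absolutely irreducible two-dimensional semistable representations of $G_{\mathbb Q_p}$. Write $\overline V$ for the semisimplified reduction. Its determinant is $\omega^r$.

Let $\mathrm{ind}(\omega_2^c)$ be the representation induced from $G_{\mathbb Q_{p^2}}$ with inertial characters $\omega_2^c,\omega_2^{pc}$ and determinant $\omega^c$. It is irreducible if and only if $p+1\nmid c$. Let $\mathrm{un}(\lambda)$ be the unramified character sending geometric Frobenius to $\bar\lambda$.

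### Previous results

*Semistable case.* The reduction $\overline V_{k,\mathcal L}$ is known for $k\le p+1$ by Breuil–Mézard [BM], Guerberoff–Park [GP] and Chitrao–Ghate [CG1] (the last for $p\geq5$). Han and Park [HP] treat unramified base fields, with Hodge–Tate weights below $p-1$.

In arbitrary weight, Bergdall–Levin–Liu [BLL] treat $v(\mathcal L)<2-\frac k2-v((k-2)!)$. Chitrao–Ghate [CG2] improve this bound for some $k\le3p+1$. Using the ghost theorem, An [An] determines most slopes of $\mathcal L$-invariants of newforms with a given generic, locally reducible reduction.

*Crystalline case.* The reduction $\overline V_{k,a_p}$ is known for $k\le 2p+1$, for slopes below $2$, and in most cases of slope $2$, sometimes assuming $p\ge5$; see the introductions of [BGV, GM]. Bhattacharya–Ghate–Vangala [BGV] treat fractional slopes below $p-1$ in large weight, with some exclusions.

One has $\overline V_{k,a_p}\cong\mathrm{ind}(\omega_2^{k-1})$ for $v(a_p)>\lfloor\frac{k-2}{p-1}\rfloor$ by [BLZ], and for $v(a_p)>\lfloor\frac{k-1}{p}\rfloor$ by [BL]. Arsovski [Ar2] reaches $\lfloor\frac{k-1}{p+1}\rfloor$ plus a logarithmic term, under mild restrictions.

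The Breuil–Buzzard–Emerton conjecture [BG, Conj. 4.1.1] says that $\overline V_{k,a_p}$ is irreducible if $k$ is even and $v(a_p)\notin\mathbb Z$. It is known for slopes below $\frac{p-1}2$ [Ar1], and in many cases for slopes below $p-2$ [BGV].

Liu–Truong–Xiao–Zhao [LTXZ] proved the ghost conjecture of [BP1] for $p\ge11$ and very generic reducible residual representations. For those residual representations they deduce the integrality of slopes and the bound $\lfloor\frac{k-1}{p+1}\rfloor$ suggested by Gouvêa [Go]. Wang [Wa] extends the ghost theorem to a non-generic case.

### New results

For $j\ge0$ put
$$h(j)=v\Big(\big(p\lfloor \tfrac{j}{p+1}\rfloor\big)!\Big),\qquad\text{and let}\qquad \mathbb E_k=\mathbb Z\cup(\tfrac k2+\mathbb Z).$$

**Theorem A.** *Let $0<v(a_p)<r/2$. For $n\ge0$ put*
$$\mu_n=h(r+2n)+h(r+2n+1)-n-v(n!)-v((r+n)!).$$
*Call $n\geq 0$ optimal if it maximizes $\sum_{j=0}^{n-1}(\mu_j-v(a_p))$.*

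1. *Let $n$ be optimal. If it is the only optimal index, or if $v(a_p)\notin\mathbb E_k$, then*
$$\overline V_{k,a_p}\cong\mathrm{ind}\big(\omega_2^{\,r-(p-1)n}\big).$$
2. *Suppose the optimal indices are exactly $n$ and $n+1$, and that $p+1$ divides none of $r+2n$, $r+2n+1$, $r+2n+2$. Put $l=\lfloor\frac{r+2n}{p+1}\rfloor$ and $A=l-n$. Then*
$$\overline V_{k,a_p}\cong\omega^A\mathrm{un}(\lambda^{-1})\oplus\omega^{r-A}\mathrm{un}(\lambda),\qquad \lambda=\frac{a_p}{p^A}\cdot\frac{n!\,(r+n)!}{l!\,(r+2n-l)!}.$$

Optimal indices exist because $\mu_n=-\frac{p-1}{p+1}n+O(\log n)$. They satisfy $n<\frac r{p-1}$ (see §6), so the recipe is finite. Slopes $\ge r/2$ are covered by [BLZ].

**Theorem B.** *Let $k\ge p+2$ and $v(\mathcal L)<-\lfloor\log_p(k-2)\rfloor$. For $1\le i<r/2$ put*
$$\nu_i=i+1-\tfrac k2+h(r-2i)+h(r-2i+1)+v((i-1)!)-v((r-i)!).$$
*Call $i$ optimal if it maximizes $\sum_{j=1}^i(v(\mathcal L)-\nu_j)$ over $0\le i<r/2$.*

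1. *Let $i$ be optimal. If it is the only optimal index, or if $v(\mathcal L)\notin\mathbb E_k$, then*
$$\overline V_{k,\mathcal L}\cong\mathrm{ind}\big(\omega_2^{\,r+(p-1)i}\big).$$
2. *Suppose the optimal indices are exactly $i-1$ and $i$, and that $p+1$ divides none of $r-2i$, $r-2i+1$, $r-2i+2$. Put $l=\lfloor\frac{r-2i}{p+1}\rfloor$ and $A=l+i$. Then*
$$\overline V_{k,\mathcal L}\cong\omega^A\mathrm{un}(\lambda^{-1})\oplus\omega^{r-A}\mathrm{un}(\lambda),\qquad \lambda=\frac{(-1)^ip^{k/2-1}\mathcal L}{p^A}\cdot\frac{(r-i)!}{(i-1)!\,l!\,(r-2i-l)!}.$$

**Theorem C.** *Let $p$ be any odd prime.*

1. *The Breuil–Buzzard–Emerton conjecture holds: if $k$ is even and $v(a_p)\notin\mathbb Z$, then $\overline V_{k,a_p}$ is irreducible.*
2. *If $v(a_p)>\lfloor\frac{k-1}{p+1}\rfloor$, then $\overline V_{k,a_p}\cong\mathrm{ind}(\omega_2^{k-1})$.*
3. *If $k\ge p+2$ and $v(\mathcal L)\le-\frac{p-1}{2(p+1)}(k-1)-\lfloor\log_p(k-2)\rfloor$, then $\overline V_{k,\mathcal L}\cong\mathrm{ind}(\omega_2^{k-1})$.*

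In particular, consider a cuspidal eigenform of even weight and level prime to $p$ whose residual representation is reducible at $p$. Its $T_p$-slope is an integer, and is at most $\frac{k-1}{p+1}$. The constant $\frac{p-1}{2(p+1)}$ in (3) is the one appearing in the conjecture of Bergdall–Pollack [BP2].

*Example.* For $p=7$ and $k=26$ we have $(\mu_0,\dots,\mu_4)=(3,2,1,0,0)$, and every slope is covered. At slope $2$ we get $\omega^2\mathrm{un}(\lambda^{-1})\oplus\omega^5\mathrm{un}(\lambda)$ with $\lambda=a_7/49$, in agreement with [GM].

*What is not proved.* We do not treat the finitely many slopes in $\mathbb E_k$ at which neither part of Theorem A or B applies. An example is $p=5$, $k=11$, $v(a_p)=\frac12$. We also do not treat $v(\mathcal L)\ge-\lfloor\log_p(k-2)\rfloor$, the prime $2$, or base fields other than $\mathbb Q_p$.

### Method

The starting point is [HP], where the filtration condition becomes an explicit interpolation problem for the logarithm. We impose a similar condition directly on the periods of $V$, written as series $\sum f_au^a$ with $a\in\mathbb Q$.

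Frobenius relates $f_a$ to $f_{pa}$, and the filtration gives $r$ linear relations in each class $a\bmod\mathbb Z$. We construct a weight function for which both kinds of relation obey a minimum principle. The minimum then occurs at one of two explicit exponents, and these give the tame inertia characters.

Reading tame inertia from valuations goes back to Serre [Se]. Generalized power series over Witt rings are used by Poonen [Po] and Kedlaya [Ke]. The polygons attached to the ghost series in [LTXZ] helped suggest the form of $\mu_n$. The proofs use neither the ghost theorem nor the $p$-adic Langlands correspondence.

## 2. A step function

Fix a real number $\Omega\ge1$. The *levels* are the integers $m=1,\dots,d$, where $d=\lceil\Omega\rceil$. Put $\kappa_m=\min(1,\Omega-m+1)$. Write $[\,\cdot\,]$ for the truth value of a statement. For $j\in\mathbb Z$ we then have
$$v_\Omega(j):=\min(v(j),\Omega)=\sum_m\kappa_m[p^m\mid j].$$

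For $\ell\in\mathbb R$ define $x,y$ by $y-x=\ell$ and $(p-1)(x+y)=r$. Put
$$N=y-px=\frac{(p+1)\ell-r}{2},\qquad M=py-x=N+r,\qquad A=(p-1)x=\frac{r-(p-1)\ell}{2}.$$
Thus $A=\ell-N$ and $M+N=\ell+p\ell$. Define right-continuous step functions of $\ell$ by
$$\epsilon_0=\lfloor\ell\rfloor-\lfloor N\rfloor=A+\{N\}-\{\ell\},$$
$$\epsilon_m=\Big\lfloor\frac{\ell}{p^m}\Big\rfloor+\Big\lfloor\frac{p\ell}{p^m}\Big\rfloor-\Big\lfloor\frac{M}{p^m}\Big\rfloor-\Big\lfloor\frac{N}{p^m}\Big\rfloor=\Big\{\frac M{p^m}\Big\}+\Big\{\frac N{p^m}\Big\}-\Big\{\frac \ell{p^m}\Big\}-\Big\{\frac{p\ell}{p^m}\Big\},\tag{1}$$
$$\rho=\epsilon_0+\sum_{m=1}^d\kappa_m\epsilon_m .$$

The *nodes* are the points $\ell_n=\frac{r+2n}{p+1}$, $n\in\mathbb Z$, at which $N=n$. A *wall of level $m$* is a node at which $p^m$ divides $M$ or $N$. Let $\bar\rho_n$ be the mean of $\rho$ on $(\ell_n,\ell_{n+1})$. The following facts are immediate from the formulas.

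* **(E1)** Between consecutive nodes, $\rho$ is nondecreasing and jumps only at integers.
* **(E2)** For $c\in\mathbb Z$, the reflection $\ell\mapsto2c-\ell$ sends $(M,N)$ to $((p+1)c-N,(p+1)c-M)$. Hence $\epsilon_0-A(c)$, and $\epsilon_m$ for $p^m\mid c$, are odd about $c$ almost everywhere.
* **(E3)** For $m\geq1$ we have $\epsilon_m\in\{0,\pm1\}$. At a wall of level $m$, the one-sided limits satisfy $\epsilon_m(\ell^+)\le0\le\epsilon_m(\ell^-)$.

An integer $c\ne\ell$ is a *mirror* of $\ell$ if there is a level $m$ such that $p^{m-1}\mid c$, $|c-\ell|<p^{m-1}$, and no wall of level $m$ lies strictly between $\ell$ and $2c-\ell$. There are finitely many mirrors. An integer strictly between two consecutive nodes is their midpoint, and is a mirror of both.

For a mirror $c$, let $s=\mathrm{sgn}(c-\ell)$, and let $\rho[\ell,c]$ be the mean of $\rho$ between $\ell$ and $2c-\ell$. On this interval the $\epsilon_i$ with $i\ge m$ can jump only at $c$. So (E2) gives
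$$\rho[\ell,c]=A(c)+\sum_{i\ge m}\kappa_i\epsilon_i(\ell^s)+\frac s2\sum_{i\ge m}\kappa_i\big([p^{i-1}\mid c]+[p^i\mid c]\big).\tag{2}$$
If $v(c)\ge d$, this mean is $A(c)$ by (E2). If $e=v(c)<d$, we may take $m=e+1$ and get
$$\rho[\ell,c]=A(c)+\sum_{i>e}\kappa_i\epsilon_i(\ell^s)+\frac{s\kappa_{e+1}}2.\tag{3}$$

**Definition 2.1.** A pair $(\ell,\mu)\in\mathbb R^2$ is *stable* if $s(\mu-\rho[\ell,c])>0$ for every mirror $c$ of $\ell$, and one of the following holds.

* *Type (a):* $\ell=\ell_n$ and $\bar\rho_n<\mu<\bar\rho_{n-1}$.
* *Type (b):* $A\in\mathbb Z$, $\ell\notin\mathbb Z$ and $\mu=\rho(\ell)$.

Stability of type (a) is an open condition on $\mu$. In both types, $x,y\in\frac1{p^2-1}\mathbb Z$ and $\{px,py\}\equiv\{x,y\}\pmod{\mathbb Z}$.

## 3. Potentials

Fix a stable pair $(\ell,\mu)$. Put
$$n_m(a)=\Big\lfloor\frac{a-x}{p^m}\Big\rfloor-\Big\lfloor\frac{a-px}{p^m}\Big\rfloor+\Big\lfloor\frac{a-y}{p^m}\Big\rfloor-\Big\lfloor\frac{a-py}{p^m}\Big\rfloor .$$
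This function on the circle $\mathbb R/p^m\mathbb Z$ jumps up by one at $x$ and $y$, and down by one at $px$ and $py$.

A *potential* for $(\ell,\mu)$ is a function $\Phi=\phi_0+\sum_m\kappa_m\phi_m$ on $\mathbb R$ with the following properties.

* **(P1)** $\phi_0(a)-a$ is bounded and $1$-periodic. For each level $m$, the function $\phi_m$ is $p^m$-periodic and $\phi_m-n_m$ has oscillation ($\sup-\inf$) at most $1$.
* **(P2)** $\Psi(t)=\Phi(pt)-\Phi(t)$ is nondecreasing, with $\Psi(x)=\mu$ and $\Psi(y)=r-\mu$.

It is *strict* if $\Psi$ is strictly increasing.

**Proposition 3.1.** *Every stable pair has a strict potential.*

### 3.1. Four points on a circle

Call a level $m$ *flat* if $n_m$ has oscillation at most $1$. In that case $\phi_m=0$ satisfies (P1).

For an integer $c\ne\ell$, let $I(c)$ be the open interval with endpoints $y$ and $x+c$. Its length is $|c-\ell|$. If $\ell\notin p^{m-1}\mathbb Z$, let $c_m^-<\ell<c_m^+$ be the adjacent multiples of $p^{m-1}$. Modulo $p^m$, the points $x,y$ cut the circle into the two arcs $I(c^\pm_{m+1})$. The points $px,py$ cut it into the two arcs $pI(c_m^\pm)$.

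Call $m$ *separated, with signs $(s',s)$*, if $\ell\notin p^{m-1}\mathbb Z$ and, modulo $p^m$, we have $px\not\equiv x$, $py\not\equiv y$, and the arcs
$$J=I(c^{s'}_{m+1}),\qquad K=pI(c_m^s)$$
are disjoint. In the rest of this section $\epsilon_m$ means $\epsilon_m(\ell)$.

**Lemma 3.2.**

1. *Suppose $\ell\notin p^{m-1}\mathbb Z$ and $\ell$ is not a wall of level $m$. Then either $m$ is flat and $\epsilon_m=0$, or $m$ is separated and $\epsilon_m=-(s+s')/2$.*
2. *Suppose $\ell$ is a wall of level $m$. Then $m$ is flat and $\epsilon_m\in\{0,-1\}$. If $\epsilon_m=-1$, then $m$ is also separated, with signs $(+,+)$.*

*Proof.* A level is flat whenever an upward and a downward jump coincide. If $px\equiv x$ or $py\equiv y$, then $\{M,N\}\equiv\{\ell,p\ell\}\pmod{p^m}$, so $\epsilon_m=0$.

In the remaining cases of (1), the four points are distinct. Order them around the circle, starting from $x$. Formula (1) gives $\epsilon_m=[y\prec px]-[py\prec px]$. The orders
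$$(x,y,px,py),\quad(x,py,px,y),\quad(x,y,py,px),\quad(x,px,py,y)$$
are separated, with signs $(-,-),(+,+),(-,+),(+,-)$ and values $\epsilon_m=1,-1,0,0$. In the other two orders the upward and downward jumps alternate, and $\epsilon_m=0$.

In (2), use (E3). If $\epsilon_m=-1$, then $p\ell\notin p^m\mathbb Z$ by formula (1). Now apply the list of orders to points slightly to the right of $\ell$ and pass to the limit. ∎

### 3.2. Proof of Proposition 3.1

For a measure $\pi$ on $\mathbb R$, write $(p^*\pi)(U)=\pi(pU)$. Suppose $(p-1)t\in p^m\mathbb Z$, where $m\ge0$. Then the $p^m$-periodic Dirac mass $\pi$ at $t$ satisfies $p^*\pi\ge\pi$.

**Step 1: the function $\phi_0$.** We take $\phi_0$ to be a distribution function of a $1$-periodic positive measure $\pi_0$, of mass one per period, with no atom at $x$ or $y$. Then $\Psi_0(t)=\phi_0(pt)-\phi_0(t)$ satisfies
$$\Psi_0(t+1)=\Psi_0(t)+p-1,\qquad \Psi_0(x)+\Psi_0(y)=r.$$

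If $A\in\mathbb Z$, take Lebesgue measure. Then $\Psi_0(x)=A=\epsilon_0$.

Otherwise $\ell$ is a non-integral node. Put $j=(p+1)(\lceil\ell\rceil-\ell)\in\{1,\dots,p\}$ and $I^\pm=I(c_1^\pm)$. The interval $(p-1)I^+$ starts at a point with fractional part $\frac j{p+1}$ and has length $\frac{(p-1)j}{p+1}$. So $I^+$ contains a point of $\frac1{p-1}\mathbb Z$ if $j\ge2$. Symmetrically, $I^-$ contains one if $j\le p-1$.

Let $\pi_0$ have mass $\theta$ at such a point of $I^-$, and mass $1-\theta$ at such a point of $I^+$. Then $\Psi_0$ is nondecreasing, and
$$\Psi_0(x)=\epsilon_0+\theta,\qquad d\Psi_0(I^+)=j-2+2\theta,\qquad d\Psi_0(I^-)=p+1-j-2\theta.$$
The *initial* value of $\theta$ is $1$ if $j=1$, is $0$ if $j=p$, and is $\frac12$ otherwise. With the initial choice of $\phi_0$, in all cases,
$$d\Psi_0(I(c))\ge1\quad\text{for all integers }c\neq\ell,\text{ provided the pair has type (a).}\tag{4}$$

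**Step 2: weights.** Let $g$ be the largest level of which $\ell$ is a wall, or $0$ if there is none. We claim that $\ell\notin p^{m-1}\mathbb Z$ for each level $m>g$. Otherwise $\ell=\ell_n$ is an integer divisible by $p^g$, and formula (1) shows that no $\epsilon_i$ jumps downward at $\ell$. This contradicts $\bar\rho_n<\bar\rho_{n-1}$. So for $m>g$, Lemma 3.2(1) applies and $\epsilon_m$ is continuous at $\ell$.

For $m>g$, put $w_m=0$ if $m$ is flat, and $w_m=\kappa_m$ otherwise. For $m\le g$, start with $w_m=0$. Consider the quantity
$$\Psi_0(x)+\sum_mw_m\epsilon_m.\tag{5}$$
In type (b) it already equals $\mu$.

In type (a), use the symmetry $(\ell,\mu)\mapsto(-\ell,r-\mu)$. It exchanges $x$ and $y$, preserves stability and potentials, and replaces the initial value of (5) by $r$ minus that value. So we may assume that (5) is initially at least $\mu$.

Now raise $w_m$ from $0$ to $\kappa_m$, successively for $m=g,g-1,\dots,1$, skipping the levels with $\epsilon_m=0$. After that, if $2\le j\le p-1$, lower $\theta$ from $\frac12$ to $0$. During this process (5) decreases continuously to $\rho(\ell)$, or to $\rho(\ell)+1$ if $j=1$.

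This final value is at most $\bar\rho_n<\mu$. Indeed (E1) applies, and when $j=1$ the function $\rho$ jumps by at least $2$ at the midpoint of $(\ell_n,\ell_{n+1})$. Stop the process when (5) equals $\mu$.

Let $m_0$ be the largest level with $w_m\epsilon_m\ne\kappa_m\epsilon_m$, or $0$ if there is none. If $m_0\ge1$, then $w_{m_0}<\kappa_{m_0}$, the lower weights vanish, and $\phi_0$ is the initial one. Call $m$ *active* if $w_m>0$. Active levels are separated and satisfy $m\ge m_0$. Put
$$\psi_i=\Psi_0(x)+\sum_{1\le m\le i}w_m\epsilon_m,\qquad Z_i(c)=2\,\mathrm{sgn}(c-\ell)\,(\psi_i-A(c)).$$
Then $\psi_d=\mu$ and $Z_0(c)=d\Psi_0(I(c))$.

**Step 3: the key inequality.** Let $m$ be active with signs $(s',s)$, and put $c=c_m^s$. We prove by induction on $m$ that
$$Z_{m-1}(c)>w_m\,\big(1+[p^m\mid c]\big).\tag{6}$$

*Case 1: no wall of level $m$ lies strictly between $\ell$ and $2c-\ell$.* Then $c$ is a mirror. If $s=-1$ then $m>g$. So in either case $\epsilon_i(\ell^s)=\epsilon_i$ for $i\ge m$. Stability and (2) give
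$$2s\Big(\mu-A(c)-\sum_{i\ge m}\kappa_i\epsilon_i\Big)>\kappa_m\big(1+[p^m\mid c]\big).$$

If $m>m_0$, the left side is $Z_{m-1}(c)$, and (6) follows. If $m=m_0$, the left side is $Z_{m-1}(c)+2(\kappa_m-w_m)$, which gives (6) when $p^m\mid c$. When $m=m_0$ and $p^m\nmid c$, use (4) instead: $Z_{m-1}(c)=Z_0(c)\ge1>w_m$.

*Case 2: there is such a wall.* We show that $p^m\nmid c$ and $Z_{m-1}(c)>1$. Put $\delta=|c-\ell|$. By assumption, $M+st$ or $N+st$ lies in $p^m\mathbb Z$ for some $t$ with $0<t<(p+1)\delta$.

The arc $K$ contains neither $x$ nor $y$. This says that
$$M+st''\notin p^m\mathbb Z\quad\text{and}\quad N+st''\notin p^m\mathbb Z\qquad\text{for }0<t''<p\delta.\tag{7}$$
Hence $t\ge p\delta$, and $t'=(p+1)\delta-t$ lies in $(0,\delta]$.

We have $M+N+st+st'=(p+1)c$. So for each $0\le i\le m$ with $p^i\mid c$, one of $M+st'$ and $N+st'$ lies in $p^i\mathbb Z$. This has three consequences.

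* By (7), $p^m\nmid c$.
* By the analogue of (7) at level $i$, no active level $i<m$ has $pI(c)$ as its arc $K$.
* We have $\delta\ge1$. In type (a), this holds because $t'\in\mathbb Z$. In type (b), we have $t'\equiv\delta\pmod{\mathbb Z}$. Equality $t'=\delta$ would give $t=p\delta$, hence $px\equiv x$ or $py\equiv y\pmod{p^m}$, which is excluded.

Therefore $Z_0(c)\ge p-1\ge2$. Moreover $Z_i(c)-Z_{i-1}(c)=2sw_i\epsilon_i$. If this is nonnegative for all $i<m$, we are done.

Otherwise let $i<m$ be the last level at which it is negative. Then $i$ is active with signs $(s,s)$. By the second consequence, $c'=c_i^s$ lies strictly between $\ell$ and $c$. By induction,
$$Z_{m-1}(c)\ge Z_i(c)=Z_{i-1}(c')+(p-1)|c-c'|-2w_i>2-w_i\ge1.$$
This proves (6).

**Step 4: the functions $\phi_m$.** Let $\Psi_m$ be the function $\Psi$ formed from $\phi_0+\sum_{1\le i\le m}\kappa_i\phi_i$. We arrange inductively that:

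* $d\Psi_m\ge\gamma_m\,d\Psi_0$ for some $\gamma_m\in(0,1]$;
* $\Psi_m$ is continuous at $x$ and $y$, with values $\psi_m$ and $r-\psi_m$.

If $m$ is not active, it is flat, and we take $\phi_m=0$.

Let $m$ be active, with arcs $J$ and $K=pI$, where $I=I(c)$. Translation by $p^{m-1}$ increases $\Psi_{m-1}$ by $(p-1)p^{m-1}$. Hence
$$d\Psi_{m-1}(I)=Z_{m-1}(c)=:Z>0.$$
Let $\pi_I$ be the probability measure $Z^{-1}d\Psi_{m-1}|_I$. Let $\pi'$ be the $p^m$-periodization of its image under $t\mapsto pt$. Then $\pi'$ is carried by $K$, and $p^*\pi'\le Z^{-1}d\Psi_{m-1}$.

Next we choose a $p^m$-periodic measure $\pi$ of mass one per period, carried by $J$. The endpoints of $pJ$ lie outside $J+p^m\mathbb Z$. So there are two possibilities.

* The interval $pJ$ contains a translate of $J$ by $p^m\mathbb Z$. Then the closure of $J$ contains a point $t$ with $(p-1)t\in p^m\mathbb Z$. It is not an endpoint, since $m$ is separated. Let $\pi$ be the periodic Dirac mass at $t$, so that $p^*\pi\ge\pi$.
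* The interval $pJ$ misses $J+p^m\mathbb Z$. Then $pJ=K$, so $J=I$ and $p^m\mid c$. Let $\pi$ be the periodization of $\pi_I$, so that $\pi\le Z^{-1}d\Psi_{m-1}$.

Let $\phi$ be the periodic function with $d\phi=\pi-\pi'$ which rises from $0$ to $1$ along $J$ and falls back to $0$ along $K$. Put $\phi_m=(w_m/\kappa_m)\phi$.

Up to a constant, $n_m$ equals $1$ on $J$ and $K$, equals $2$ on the gap after $J$, and equals $0$ on the gap after $K$. So $\phi-n_m$ has oscillation at most $1$. If $w_m<\kappa_m$, the level is also flat, and (P1) follows by convexity.

The function $\phi$ is continuous at $x,y,px,py$, and
$$\phi(px)-\phi(x)=-\tfrac{s+s'}2=\epsilon_m,\qquad\phi(py)-\phi(y)=-\epsilon_m.$$
Finally,
$$d\Psi_m=d\Psi_{m-1}+w_m(p^*\pi-\pi-p^*\pi'+\pi')\ \ge\ \Big(1-\frac{w_m(1+[p^m\mid c])}{Z}\Big)d\Psi_{m-1}.$$
The constant is positive by (6). This completes the induction, and we obtain a potential for $(\ell,\mu)$.

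**Step 5: strictness.** If $\pi_0$ is Lebesgue measure, the potential is strict. Otherwise the pair has type (a). Replacing $\phi_0(a)$ by $(1-\gamma_d)\phi_0(a)+\gamma_da$ gives a strict potential for $(\ell,\mu')$, for some $\mu'$.

By openness, Steps 1–4 give potentials for $(\ell,\mu'')$ for all $\mu''$ near $\mu$. A suitable convex combination of one of these with the strict potential is a strict potential for $(\ell,\mu)$. ∎

## 4. Periods as Hahn series

Let $G_\infty$ be the absolute Galois group of $\mathbb Q_p(p^{1/p^\infty})$. Since $D$ is effective and admissible, every element of $V$ takes values in $B^+_{\rm st}\otimes E$ [Ki, Prop. 2.1.5]. As a $G_\infty$-representation, $V$ is therefore the space of pairs $f=(f^X,f^Y)$ in $B^+_{\rm cris}\otimes E$ satisfying
$$\varphi f^X=\alpha f^X,\qquad\varphi f^Y=\beta f^Y,\qquad\big(1+\xi\log(u/p)\big)f^X+f^Y\in\mathrm{Fil}^r.\tag{8}$$
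The parameters are as follows.

* For $V_{k,a_p}$ with $v(a_p)<r/2$, take $\xi=0$, and let $\alpha,\beta$ be the roots of $T^2-a_pT+p^r$, with $v(\alpha)=v(a_p)$. Here $f^X$ and $f^Y$ are the images of the eigencomponents of $e_1$. Note that $\alpha/a_p$ is a principal unit.
* For $V_{k,\mathcal L}$ as in Theorem B, take $\alpha=p^{k/2-1}$, $\beta=p^{k/2}$ and $\xi=\mathcal L^{-1}$. Here $e_2\mapsto\xi f^X$ and $e_1\mapsto f^Y+\xi f^X\log u$.

In both cases $\mu:=v(\alpha)$ lies in $(0,r/2)$, and $v(\beta)=r-\mu$.

Let $\breve E=W(\overline{\mathbb F}_p)\otimes_{\mathbb Z_p}E$. Give it the $E$-linear Frobenius $\sigma$, and the additive norm $v$ defined by the lattice $W(\overline{\mathbb F}_p)\otimes\mathcal O_E$. Let $\mathcal H$ be the ring of formal series
$$\sum_{a\in\mathbb Q_{\ge0}}f_au^a,\qquad f_a\in\breve E,$$
such that $\{a:v(f_a)+a<C\}$ is bounded and well ordered for every $C$. It is complete for the additive norm $\inf_a(v(f_a)+a)$.

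**Lemma 4.1.** *There is an embedding of $E[u]$-algebras $B^+_{\rm cris}\otimes E\hookrightarrow\mathcal H$ with the following properties.*

1. *$\varphi$ acts by $\sum f_au^a\mapsto\sum\sigma(f_a)u^{pa}$.*
2. *$\mathrm{Fil}^r$ maps into $(u-p)^r\mathcal H$.*
3. *There is a $\tau\in G_\infty$, lifting a topological generator of tame inertia, which multiplies each $f_a$ by the Teichmüller lift of $\chi(a)$. Here $\chi:\mathbb Q/\mathbb Z\to\overline{\mathbb F}_p^\times$ is a character with $\chi(\frac1{p^2-1})=\omega_2(\tau)$.*
4. *There is an arithmetic Frobenius $\sigma\in G_\infty$ which acts by $\sigma$ on each $f_a$. It satisfies $\omega(\sigma)=-1$.*

*Proof.* The Hahn field $H=\overline{\mathbb F}_p((\bar u^{\mathbb Q}))$ is complete and algebraically closed [Po]. Embed $\mathbb C_p^\flat$ in it by sending $p^\flat$ to $\bar u$.

The $p$-adic completion of the ring of Hahn series over $W(\overline{\mathbb F}_p)$ with exponents in $\mathbb Q_{\ge0}$ is a strict $p$-ring with residue ring $\mathcal O_H$. So it equals $W(\mathcal O_H)$, with $u^a$ the Teichmüller lift of $\bar u^a$. This gives a map $A_{\rm inf}[1/p]\to\mathcal H$ satisfying (1).

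This map is an isometry for the Gauss valuation $\sum[z_i]p^i\mapsto\min_i(i+v(z_i))$. Indeed, if $i$ attains the minimum, then the coefficient of $u^{v(z_i)}$ has valuation exactly $i$.

The completion of $A_{\rm inf}[1/p]$ for this valuation is $B^+_{\max}$. It contains $B^+_{\rm cris}$, and its filtration is given by the powers of $u-p$ ([Co, §III], [FF, §1.10]). This gives the embedding, together with (1) and (2).

Choose $\chi$ injective on the prime-to-$p$ part of $\mathbb Q/\mathbb Z$. The automorphism $\bar u^a\mapsto\chi(a)\bar u^a$ and the coefficientwise Frobenius of $H$ are isometries fixing $\mathbb F_p((\bar u))$. So they preserve $\mathbb C_p^\flat$, and by tilting they define elements $\tau,\sigma\in G_\infty$. Their action on the roots $(\bar u^{1/n})^\sharp$ of $p$ gives (3), and shows that $\sigma$ fixes a $(p-1)$-th root of $p$. Since $\omega$ is the Kummer character of $(-p)^{1/(p-1)}$, we get $\omega(\sigma)=-1$. ∎

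A *point* is a pair consisting of a colour, $X$ or $Y$, and a position in $\mathbb Q_{>0}$. In arithmetic expressions a point stands for its position. An element $f\in V$ has a coefficient $f_a$ at each point $a$. The constant terms vanish because $v(\alpha),v(\beta)>0$. The Frobenius equations in (8) read
$$f_{(X,pt)}=\alpha^{-1}\sigma f_{(X,t)},\qquad f_{(Y,pt)}=\beta^{-1}\sigma f_{(Y,t)}.\tag{9}$$

For a polynomial $Q$, put
$$\Lambda_a(Q)=\begin{cases}Q(a)+\xi Q'(a)&\text{if $a$ has colour }X,\\ Q(a)&\text{if $a$ has colour }Y.\end{cases}$$
Then, for every $b\in\mathbb Q$,
$$\sum_{a\equiv b\ (\mathrm{mod}\ \mathbb Z)}p^{a-b}\Lambda_a(Q)f_a=0\qquad\text{whenever }\deg Q<r.\tag{10}$$

To see this, replace the logarithm in (8) by its Taylor polynomial of degree less than $r$ at $u=p$. Keep the terms with exponents in $b+\mathbb Z$, divide by $u^{\{b\}}$, and put $u=pT$. By Lemma 4.1(2), the result is a power series on the closed unit disc which is divisible by $(T-1)^r$. Now apply $Q(\{b\}+T\frac d{dT})$ and evaluate at $T=1$.

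## 5. The minimum principle

In this section $(\ell,\mu)$ is a stable pair with $\mu=v(\alpha)$. We assume:

**(H)** $v(j)<\Omega$ for all integers $0<j<M$. Moreover, either $\xi=0$ and $N\ge0$, or $v(\xi)=\Omega$ and $N\le0$.

Fix a strict potential $\Phi$. Since $\Psi(0)=0<\mu<r-\mu$, we have $0<x<y$. Let $S$ be the set of $X$-points in $[x,px)$ together with the $Y$-points in $[y,py)$.

Then $n_m(a)$ counts the points of $S$ congruent to $a$ modulo $p^m$. Each class modulo $\mathbb Z$ contains exactly $r$ points of $S$, because $\{px,py\}\equiv\{x,y\}$ and the two intervals have total length $r$. For $b\in S$, let $S_b$ be the set of the other $r-1$ points of $S$ in its class.

**Lemma 5.1.** *For $b\in S$ there are constants $C(b,a)\in E$ such that*
$$f_b=\sum_{a\notin S,\ a\equiv b\ (\mathrm{mod}\ \mathbb Z)}C(b,a)f_a\qquad\text{for all }f\in V.\tag{11}$$
*They satisfy $v(C(b,a))\ge\Phi'(a)-\Phi'(b)$ for every function $\Phi'$ with property (P1).*

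*Proof.* We look for a polynomial
$$Q_b=\prod_{s\in S_b}(T-s-t_s)$$
with $\Lambda_s(Q_b)=0$ for all $s\in S_b$. If $\xi=0$, take all $t_s=0$.

If $\xi\ne0$, take $t_s=0$ for the $Y$-points, and for those $X$-points which share their position with a $Y$-point of $S_b$. For the remaining $X$-points, the condition $\Lambda_s(Q_b)=0$ reads
$$t_s=\xi\Big(1+\xi\sum_{s'\in S_b\setminus\{s\}}\frac1{s-s'-t_{s'}}\Big)^{-1}.$$
By (H), $v(s-s')<v(\xi)$ in this sum. So the system is a contraction on the polydisc $v(t_s)\ge\Omega$. Its solution has $v(t_s)=\Omega$.

At any $a\equiv b\pmod{\mathbb Z}$, the factor of $Q_b$ indexed by $s$ has valuation at least $v_\Omega(a-s)$, and so does $\xi$. Hence
$$v(\Lambda_a(Q_b))\ge\sum_{s\in S_b}v_\Omega(a-s)=\sum_m\kappa_m\big(n_m(a)-[p^m\mid a-b]\big).$$

Equality holds for $a=b$. If no point of $S_b$ has the same position as $b$, this follows from (H). Otherwise $\xi\neq0$, and the point $s\in S_b$ at that position contributes a factor of valuation exactly $\Omega$. That factor is $\xi$ if $b$ has colour $X$, and is $-t_s$ if $b$ has colour $Y$.

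Now (10) gives (11), with $C(b,a)=-p^{a-b}\Lambda_a(Q_b)/\Lambda_b(Q_b)$. We obtain
$$v(C(b,a))\ge a-b+\sum_m\kappa_m\big(n_m(a)-n_m(b)+[p^m\nmid a-b]\big).$$
By (P1), the right side is at least $\Phi'(a)-\Phi'(b)$. ∎

From now on, $x$ and $px$ denote the $X$-points at those positions, and $y$ and $py$ denote the $Y$-points. For $0\ne f\in V$ put
$$\zeta(a)=v(f_a)+\Phi(a),\qquad \zeta_0=\inf_a\zeta(a).$$
The infimum is finite, because $\Phi(a)-a$ is bounded.

**Proposition 5.2.** *We have $\zeta_0=\min(\zeta(x),\zeta(y))$. Moreover, there is $\eta>0$ such that $\zeta(a)\ge\zeta_0+\eta$ for all $a\notin S$ other than $px$ and $py$.*

*Proof.* Let $a\notin S$, and let $z\in\{x,y\}$ be the left endpoint of the interval of its colour. We define an offset $o(a)$, and a point $a^*$ of the same colour.

* If $a\ge pz$, write $a=p(z+o(a))$ with $o(a)\ge0$, and put $a^*=z+o(a)$.
* If $a<z$, write $a=z+o(a)$ with $o(a)<0$, and put $a^*=p(z+o(a))$.

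By (9) and (P2),
$$\zeta(a)=\zeta(a^*)+\big|\Psi(z+o(a))-\Psi(z)\big|.\tag{12}$$
Iterating $a\mapsto a^*$ leads into $S$. Conversely, by Lemma 5.1, each $b\in S$ is congruent modulo $\mathbb Z$ to some $a\notin S$ with $\zeta(a)\le\zeta(b)$. So $\zeta_0$ is the infimum of $\zeta$ on the complement of $S$.

Choose $\delta>0$ with $p\delta<(p-1)x$ and $2p\delta<\frac1{p^2-1}$. By strictness, there is $\eta>0$ such that the last term of (12) is at least $\eta$ whenever $|o(a)|\ge\delta$.

Call $a\notin S$ *low* if $\zeta(a)<\zeta_0+\eta$. A low point has $|o(a)|<\delta$, so $a^*\in S$. Hence there is a low point $a'\equiv a^*\pmod{\mathbb Z}$. The four endpoints lie in $\frac1{p^2-1}\mathbb Z$, so this congruence forces
$$o(a')=o(a)/p\quad\text{if }o(a)\ge0,\qquad\qquad o(a')=p\,o(a)\quad\text{if }o(a)<0.$$

Now iterate $a\mapsto a'$. If $o(a)<0$, the offsets eventually leave $(-\delta,\delta)$, which is impossible. If $o(a)>0$, we obtain an infinite strictly decreasing sequence of low points of one colour. This contradicts the well-ordering condition in $\mathcal H$.

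So every low point is $px$ or $py$. Finally, (12) gives $\zeta(px)=\zeta(x)$ and $\zeta(py)=\zeta(y)$. ∎

**Theorem 5.3.** *Let $(\ell,\mu)$ be stable and assume (H). Put $n=\lfloor N\rfloor$ and $l=\lfloor\ell\rfloor$.*

* *In type (a), $\overline V\cong\mathrm{ind}(\omega_2^{\,r-(p-1)n})$.*
* *In type (b), $A=l-n$ and $\overline V\cong\omega^A\mathrm{un}(\lambda^{-1})\oplus\omega^{r-A}\mathrm{un}(\lambda)$. Here $\lambda$ is given by the formula in Theorem A, or by the formula in Theorem B with $i=-n$.*

*Proof.* By Proposition 5.2, the map $f\mapsto(f_x,f_y)$ is injective on $V$. The element $\tau$ acts on the two coordinates through the Teichmüller lifts of $\chi(x)$ and $\chi(y)$.

*Type (a).* Here $y\equiv px\pmod{\mathbb Z}$ and $(p^2-1)x=r-(p-1)n=:q$. So $\tau$ is killed on $V$ by the minimal polynomial over $\mathbb Q_p$ of the Teichmüller lift of $\chi(x)$. Every inertial character of $\overline V$ is therefore $\omega_2^q$ or $\omega_2^{pq}$. If $p+1\nmid q$, then $\overline V$ is irreducible, and its determinant identifies it as $\mathrm{ind}(\omega_2^q)$.

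Suppose $p+1\mid q$. Then inertia acts on $\overline V$ by scalars, and it remains to show that $\sigma$ has trace zero on $\overline V$. Potentials exist for values of $\mu$ slightly larger and slightly smaller than the given one. Applying Lemma 5.1 to them gives
$$v(C(x,px))>\mu,\qquad v(C(y,py))>r-\mu.$$
Then (9), (11) and Proposition 5.2 give
$$f_x\approx C(x,py)\beta^{-1}\sigma f_y,\qquad f_y\approx C(y,px)\alpha^{-1}\sigma f_x.$$
The errors have valuation greater than $\zeta_0-\Phi(x)$ and $\zeta_0-\Phi(y)$ respectively.

The second relation shows that $\zeta(x)>\zeta_0$ would imply $\zeta(y)>\zeta_0$. Hence $\zeta(x)=\zeta_0$. Substituting the second relation into the first gives
$$v(f_x-\gamma\sigma^2f_x)>v(f_x)$$
for a constant $\gamma\in E$ independent of $f$.

So $f\mapsto f_x$ embeds $V$ in $\breve E$. The reduction of the induced lattice is a two-dimensional subspace of $\overline{\mathbb F}_p\otimes_{\mathbb F_p}\mathbb F$ on which $\sigma^2$ is a scalar, where $\mathbb F$ is the residue field of $E$. The eigenspaces of $\sigma$ on $\overline{\mathbb F}_p\otimes\mathbb F$ are one-dimensional over $\mathbb F$. So $\sigma$ is not a scalar on this subspace, and its trace is zero.

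*Type (b).* We have $A=\epsilon_0=l-n$. The values $\chi(x)=\omega(\tau)^A$ and $\chi(y)=\omega(\tau)^{r-A}$ lie in $\mathbb F_p^\times$, and they are distinct because $\ell\notin\mathbb Z$. Since $\det\overline V=\omega^r$, both Teichmüller lifts occur as eigenvalues of $\tau$ on $V$.

Let $f$ be an eigenvector for the first. Then $f_y=0$, so $\zeta(x)=\zeta_0$. Since $\sigma\tau\sigma^{-1}=\tau^p$, we have $\sigma f=\tilde\lambda f$ for some $\tilde\lambda\in\mathcal O_E^\times$.

Write $\sim$ for equality up to a principal unit. As $py\not\equiv x\pmod{\mathbb Z}$, equations (9), (11) and Proposition 5.2 give
$$C(x,px)\,\alpha^{-1}\tilde\lambda\sim1.$$

The set $S_x$ consists of the $X$-points $x+j$ with $1\le j<A$, and the $Y$-points $x+j$ with $l<j\le r+n$. By (H), the shifts $t_s$ change the nonzero factors only by principal units. Hence
$$C(x,px)\sim(-p)^A\prod_{j=l+1}^{r+n}\frac{j-A}{j}.$$
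In the semistable case one factor $j-A$ is zero, and it is to be replaced by $-\xi$.

The denominator is $(r+n)!/l!$. The numerator is $(r+2n-l)!/n!$ in the crystalline case, and $(-1)^i\xi\,(i-1)!\,(r-2i-l)!$ in the semistable case. Thus $\tilde\lambda\sim(-1)^A\lambda$, and in particular $\lambda$ is a unit.

Since $\omega(\sigma)=-1$, the corresponding constituent of $\overline V$ is $\omega^A\mathrm{un}(\lambda^{-1})$. The determinant gives the other one. ∎

## 6. Proofs of Theorems A, B and C

It remains to produce stable pairs. The node $\ell_0=\frac r{p+1}$ is a wall of every level, and $A(\ell_0)=\ell_0$.

Let $m_1\ge0$ be the least integer with $p^{m_1+1}\ge r$. For $k\ge3$ we have $m_1=\lfloor\log_p(k-2)\rfloor$. Formula (1) shows that
$$\epsilon_m=1\quad\text{on }(0,\ell_0),\qquad\text{for all }m>m_1.\tag{13}$$

**Lemma 6.1.** *Assume $\Omega>m_1$.*

1. *The mean $\bar\rho_0$, and the means $\rho[\ell_0,c]$ for mirrors $c>\ell_0$, are less than $\ell_0+\frac12$. If $\Omega$ is sufficiently large, they are at most $\lfloor\ell_0\rfloor$.*
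2. *The mean $\bar\rho_{-1}$, and the means $\rho[\ell_0,c]$ for mirrors $c<\ell_0$, either equal $r/2$ or exceed $\ell_0+\Omega-m_1-\frac12$.*

*Proof.* (1) Either $\bar\rho_0$ is a mirror mean, or $\bar\rho_0=\rho(\ell_0)\le\lfloor\ell_0\rfloor$ by (E3). For a mirror $c>\ell_0$, formula (3) and (E3) give
$$\rho[\ell_0,c]\le A(c)+\tfrac12<\ell_0+\tfrac12.$$

Put $l=\lfloor\ell_0\rfloor$ and $j=(p+1)(l+1)-r\ge1$. Then $A(l+1)=l+1-\frac j2$. So $A(c)+\frac12\le l$, unless $c=l+1$ and $j\le2$.

In that case put $e=v(c)$, and assume $\Omega\ge e+1$. Formula (1) gives
$$\epsilon_{e+1}(\ell_0)=-1+\Big\lfloor\frac{c-1}{p^{e+1}}\Big\rfloor-\Big\lfloor\frac{c-j}{p^{e+1}}\Big\rfloor .$$
This equals $-1$ unless $j=2$ and $p^{e+1}\mid c-1$. But then $c=\ell_1$ would be a wall of level $e+1$, and so not a mirror. Hence (3) gives $\rho[\ell_0,c]\le A(c)-\frac12\le l$.

(2) Either $\bar\rho_{-1}$ is a mirror mean, or
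$$\bar\rho_{-1}=\rho(\ell_0^-)\ge\lceil\ell_0\rceil+\Omega-m_1$$
by (E3) and (13). A mirror of a positive number is nonnegative. The mirror $c=0$ has mean $A(0)=r/2$. If $0<c<\ell_0$, then $pc<r$, so $v(c)<m_1$. Now (3), (E3) and (13) give
$$\rho[\ell_0,c]\ge A(c)+\Omega-m_1-\tfrac12,$$
and $A(c)>\ell_0$. ∎

### Proof of Theorems A and B

Put
$$R(\ell)=\int_{\ell_0}^\ell(\rho-\mu).$$
By (E1), $R$ is convex between consecutive nodes. The mirror condition in Definition 2.1 says that $R(2c-\ell)<R(\ell)$. The type (a) condition says that $R(\ell_{n\pm1})<R(\ell_n)$.

*Setup for Theorem A.* Take $\Omega$ to be a large integer. We require that $p^\Omega>r+n+1$ for every optimal $n$, and that the means in Lemma 6.1(2) exceed $\mu$. Let $L$ be the node with $M=p^\Omega$, and put $\mathcal I=[\ell_0,L]$.

On $\mathcal I$, the expression (1) vanishes for $m>\Omega$. Legendre's formula then gives
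$$\rho=2v\big((p\lfloor\ell\rfloor)!\big)-\lfloor N\rfloor-v(\lfloor N\rfloor!)-v(\lfloor M\rfloor!).$$
Averaging over the two halves of $(\ell_n,\ell_{n+1})$ gives $\bar\rho_n=\mu_n$.

*Setup for Theorem B.* Take $\Omega=-v(\mathcal L)>m_1\ge1$, and put $\mathcal I=(0,\ell_0]$. By (13), on $(\ell_{-i},\ell_{-i+1})\subset\mathcal I$ we have
$$\rho=\epsilon_0+\Omega+\sum_{m\ge1}(\epsilon_m-1)=\Omega+i+2v\big((p\lfloor\ell\rfloor)!\big)+v((i-1)!)-v((r-i)!).$$
So $\bar\rho_{-i}-\mu=\nu_i-v(\mathcal L)$.

Since $r\ge4$, we have $\ell_0+\frac12\le\frac{r-1}2=\mu$. Hence the means in Lemma 6.1(1) are less than $\mu$.

At the other end of $\mathcal I$, let $\ell_j\le0<\ell_{j+1}$. Then $\bar\rho_j\ge r/2>\mu$. For odd $r$ this follows from (E2). For even $r$ we have $\bar\rho_j=\rho(0)$, with $\epsilon_0(0)=r/2$ and $\epsilon_m(0)\ge0$.

*Stability.* In both setups, the optimal indices correspond to the nodes of $\mathcal I$ at which $R$ is largest. By convexity, this is the maximum of $R$ on $\mathcal I$. It is attained only within the convex hull of the optimal nodes.

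Let $\ell$ be a point at which this maximum is attained. It satisfies (H). Let $c$ be a mirror of $\ell$. If $c=0$, the mirror inequality holds because $r/2>\mu$. Otherwise $|c-\ell|<c$, so $2c-\ell>0$.

The nodes $\ell_0$ and $L$ are walls of every level. Hence $2c-\ell\in\mathcal I$, unless $\ell=\ell_0$ and $c$ lies on the side away from $\mathcal I$. That side was handled above by Lemma 6.1.

So a stability inequality can fail only through an equality $R(\ell')=R(\ell)$, where $\ell'\in\mathcal I$ is a mirror image of $\ell$ or, in type (a), an adjacent node.

*Part (1).* Let $\ell$ be an optimal node. Any such $\ell'$ is again a node, so it would be a second optimal node. We show that this forces the slope to lie in $\mathbb E_k$.

If $\ell'$ is adjacent to $\ell$, then $v(a_p)=\mu_j\in\mathbb Z$ in Theorem A, and $v(\mathcal L)=\nu_j\in\frac k2+\mathbb Z$ in Theorem B.

Suppose $\ell'=2c-\ell$. Then $\mu=\rho[\ell,c]$. We have $0<c<p^\Omega$ in the first setup, and $0<pc<r$ in the second. In both cases $\kappa_{v(c)+1}=1$. Also $A(c)\in\frac r2+\mathbb Z$. In Theorem A, formula (3) gives $v(a_p)\in\frac k2+\mathbb Z$. In Theorem B, formulas (3) and (13) give $\frac k2-1\in\frac k2+\Omega+\mathbb Z$, so $v(\mathcal L)\in\mathbb Z$.

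Under the hypothesis of part (1), the pair $(\ell,\mu)$ is therefore stable of type (a), and Theorem 5.3 applies.

*Part (2).* Let the two optimal nodes be $\ell_n$ and $\ell_{n+1}$, with $n=-i$ in Theorem B. By hypothesis, $[\ell_n,\ell_{n+1}]$ contains no integer. So $\rho$ is constant on its interior, with value $\mu$.

Since $A(\ell_{n+1})<l-n<A(\ell_n)$, there is an interior point $\ell$ with $A=l-n$. Every mirror image of $\ell$ lies outside $[\ell_n,\ell_{n+1}]$, so the mirror inequalities are strict. Thus $(\ell,\mu)$ is stable of type (b), and Theorem 5.3 applies. ∎

We saw in §5 that a stable pair with $\mu>0$ has $x>0$. For a node this means $n<\frac r{p-1}$. In Theorem A, the largest optimal index becomes the unique one when $\mu$ is decreased slightly. So all optimal indices satisfy $n<\frac r{p-1}$, as claimed in the introduction.

### Proof of Theorem C

If $v(a_p)\ge r/2$, then $v(a_p)>\lfloor\frac{k-2}{p-1}\rfloor$, and $\overline V_{k,a_p}\cong\mathrm{ind}(\omega_2^r)$ by [BLZ]. This gives (1) and (2) in that range. So in (1) and (2) assume $v(a_p)<r/2$.

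(1) For even $k$ we have $\mathbb E_k=\mathbb Z$, so Theorem A(1) applies. The exponent $r-(p-1)n$ is odd, and hence not divisible by $p+1$.

(2) Take $\Omega$ large. By Lemma 6.1, the pair $(\ell_0,v(a_p))$ is stable of type (a). Apply Theorem 5.3.

(3) Here $\Omega=-v(\mathcal L)\ge\frac r2-\ell_0+m_1$. By Lemma 6.1, the pair $(\ell_0,\frac{r-1}2)$ is stable of type (a). Apply Theorem 5.3. ∎

## References

* [An] J. An, *Slope distributions of $\mathscr L$-invariants for modular forms*, arXiv:2411.03278.
* [Ar1] B. Arsovski, *On the reductions of certain two-dimensional crystalline representations*, I and III, arXiv:1711.03057 and arXiv:2102.13568.
* [Ar2] B. Arsovski, *Limiting measures of supersingularities*, preprint.
* [BG] K. Buzzard and T. Gee, *Slopes of modular forms*, in Families of automorphic forms and the trace formula, Springer, 2016.
* [BGV] S. Bhattacharya, E. Ghate and R. Vangala, *Reductions of crystalline representations of fractional slope $<p-1$*, arXiv:2607.00930.
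* [BL] J. Bergdall and B. Levin, *Reductions of some two-dimensional crystalline representations via Kisin modules*, arXiv:1908.09036.
* [BLL] J. Bergdall, B. Levin and T. Liu, *Reductions of 2-dimensional semistable representations with large $\mathcal L$-invariant*, J. Inst. Math. Jussieu 22 (2023).
* [BLZ] L. Berger, H. Li and H. J. Zhu, *Construction of some families of 2-dimensional crystalline representations*, Math. Ann. 329 (2004).
* [BM] C. Breuil and A. Mézard, *Multiplicités modulaires et représentations de $\mathrm{GL}_2(\mathbf Z_p)$ et de $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ en $\ell=p$*, Duke Math. J. 115 (2002).
* [BP1] J. Bergdall and R. Pollack, *Slopes of modular forms and the ghost conjecture*, IMRN (2019).
* [BP2] J. Bergdall and R. Pollack, *New phenomena arising from $\mathcal L$-invariants of modular forms*, arXiv:2407.17411.
* [CG1] A. Chitrao and E. Ghate, *Reductions of semi-stable representations using the Iwahori mod $p$ local Langlands correspondence*, preprint.
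* [CG2] A. Chitrao and E. Ghate, *Reduction mod $p$ of semi-stable representations of some super-Breuil weights*, arXiv:2604.16867.
* [Co] P. Colmez, *Théorie d'Iwasawa des représentations de de Rham d'un corps local*, Ann. of Math. 148 (1998).
* [FF] L. Fargues and J.-M. Fontaine, *Courbes et fibrés vectoriels en théorie de Hodge $p$-adique*, Astérisque 406 (2018).
* [GM] E. Ghate and S. Majumder, *Reductions of Galois representations of slope 2*, arXiv:2610.19293.
* [Go] F. Gouvêa, *Where the slopes are*, J. Ramanujan Math. Soc. 16 (2001).
* [GP] L. Guerberoff and C. Park, *Semistable deformation rings in even Hodge–Tate weights*, Pacific J. Math. 298 (2019).
* [HP] S. Han and C. Park, *On families of strongly divisible modules of rank 2*, arXiv:2503.03994.
* [Ke] K. Kedlaya, *Power series and $p$-adic algebraic closures*, J. Number Theory 89 (2001).
* [Ki] M. Kisin, *Crystalline representations and $F$-crystals*, Progr. Math. 253 (2006).
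* [LTXZ] R. Liu, N. X. Truong, L. Xiao and B. Zhao, *Slopes of modular forms and geometry of eigencurves*, arXiv:2302.07697.
* [Po] B. Poonen, *Maximally complete fields*, Enseign. Math. 39 (1993).
* [Se] J.-P. Serre, *Propriétés galoisiennes des points d'ordre fini des courbes elliptiques*, Invent. Math. 15 (1972).
* [Wa] L. Wang, *The local and global ghost theorems in the non-generic case*, arXiv:2609.16714.
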